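# The cofinality-quantifier model C\* satisfies GCH under large cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kennedy, Magidor and Väänänen asked whether their inner model $C^*$ satisfies CH when $V$ has large cardinals, and whether it can contain a measurable cardinal. We answer both questions positively. If there is a measurable cardinal of Mitchell order 2, then $C^*$ is a Prikry-type extension of an iterate of an explicit countable mouse, and it satisfies GCH. We also determine in ZFC which sound mice projecting to $\omega$ belong to $C^*$. Finally, $L[U]$ is the $C^*$ of one of its set-generic extensions.

## 1. Introduction

The model $C^*$ is built like $L$, using first-order logic with the quantifier "has cofinality $\omega$". Equivalently, $C^*=L[\mathrm{Cof}_\omega]$, where $\mathrm{Cof}_\omega$ is the class of ordinals of cofinality $\omega$. The paper introducing it [KMV1] ends with two questions.

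1. Can $C^*$ contain measurable cardinals?
2. Does $C^*$ satisfy CH if $V$ has large cardinals?

The first is recorded as open again in [Y], and the second in [KMV2].

**Previous results.** Kennedy, Magidor and Väänänen [KMV1] proved from large cardinals that the relativized model $C^*(x)$ satisfies CH for a cone of reals $x$. They showed that CH can consistently fail in $C^*$, and that $C^*$ contains the Dodd–Jensen core model. They also showed that if $V=L[U]$, then $C^*$ is a Prikry extension of an iterate of $V$. Ya'ar [Y] extended the last two results to short sequences of measures.

Welch [W] showed that $C^*$ contains the sharp for a proper class of measurables, if it exists. He conjectured that $C^*$ contains no mouse with a measurable of Mitchell order $\omega_1$. Welch [W] and Henney-Turner and Welch [HW] represented $L[\mathrm{Card}]$ and fragments of $L[\mathrm{Reg}]$ as Prikry-type extensions of iterates of mice. Friedman [F] uses iterates of a mouse to bound models of this kind from both sides.

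**New results.** Let $\Gamma$ be a definable class of infinite regular cardinals that contains some but not all of them. Put
$$P=\{\alpha:\operatorname{cf}\alpha\in\Gamma\},\qquad C=L[P].$$
The case $\Gamma=\{\omega\}$ gives $C^*$.

Call a measure $U_\kappa$ of a mouse *isolated* if some $A\in U_\kappa$ satisfies $A\cap\mu\notin U_\mu$ for all measurable $\mu<\kappa$. Call a mouse *small* if every active initial segment of it, proper or not, has an isolated top measure. If some mouse is not small, there is a least one, $\mathfrak m$ (Lemma 1). It is countable. It exists if $0^{\rm sword}$ exists, and hence if there is a measurable cardinal of Mitchell order 2, a strong cardinal, or a Woodin cardinal.

**Theorem A.** *Suppose $\mathfrak m$ exists. There is an iteration of $\mathfrak m$ of length $\mathrm{Ord}$, leaving behind an inner model $N$, and a class $X$ of its critical points, such that:*

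1. *$C=\bigcup_\theta N[X\cap\theta]$, and each $N[X\cap\theta]$ lies inside a generic extension of $N$ by a Magidor iteration of Prikry forcings.*
2. *$C$ satisfies GCH. It has the same cardinals as $N$ and the same reals as $\mathfrak m$.*
3. *$C$ has no measurable cardinal.*

**Theorem B** (ZFC). *Every mouse in $C$ is small. A sound mouse projecting to $\omega$ belongs to $C$ if and only if it is small.*

**Theorem C.** *If $V=L[U]$, there is a set-generic extension $W$ with $(C^*)^W=L[U]$. Hence "$C^*$ has a measurable cardinal" is equiconsistent with a measurable cardinal.*

Theorem B gives $0^{\rm sword}\notin C^*$, and so implies Welch's conjecture. I recall unpublished upper bounds on the reals of $C^*$ due to Magidor and Schindler, and claim no priority for that coarse consequence. The point of Theorem B is the exact boundary.

**Method.** We start from the idea behind Theorem 2 of Eskew and Friedman [EF], which goes back to Bukovský and Dehornoy. An iterated ultrapower loses information about countable sequences. The sequence generated by the iteration is Prikry generic, and adjoining it restores that information. We apply this to all measures of a mouse at once, adjoining exactly the critical points that $P$ detects.

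The difficulty is that $P$ also detects critical points of the top measure, which is iterated out of the universe. If that measure is isolated, these points reveal it to $C$. If it is not, we show that after a collapse they can be hidden in the Prikry sequences of the other measures. This makes the upper and lower bounds meet.

## 2. Preliminaries

Until Section 7, $\operatorname{cf}$ denotes cofinality in $V$. The structure $(C,\in,P)$ satisfies ZFC in the language with $P$.

### Mice

We use mice with measures of order zero, as in [Z]. Write $\operatorname{ht}M$ for the ordinal height of $M$. Write $M\|\beta$ for the initial segment of height $\beta$, and $M|\beta$ for that segment without its top measure. The top measure of an active premouse lives on its largest cardinal.

For a cardinal $\delta$ of $M$, let $\delta^{+M}$ be the next cardinal of $M$, or $\operatorname{ht}M$ if there is none. We call $\delta$ *measurable in $M$* if $M\|\delta^{+M}$ is active, and write $U_\delta$ for that measure. It concentrates on regular non-measurable cardinals. If $M'$ is the ultrapower by $U_\delta$, then $M'|\delta^{+M'}=M|\delta^{+M}$ and $\delta$ is not measurable in $M'$.

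Let $\rho_n(M)$ be the $n$th projectum, with $\rho_0(M)=\operatorname{ht}M$. For a cardinal $\delta$ of $M$, say that $M$ is *sound above $\delta$, with degree $n$*, if:

- $M$ is $n$-sound and $\rho_{n+1}(M)\le\delta<\rho_n(M)$;
- the $n$th reduct of $M$, an amenable expansion of $M|\rho_n(M)$, is the $\Sigma_1$-hull of $\delta$ and the standard parameter.

We use these standard facts from [Z].

**(M1)** Being a mouse is absolute between $V$ and inner models of ZFC. The mouse order is well-founded. A mouse is equivalent in this order to its simple iterates, and lies strictly above its proper initial segments.

**(M2)** If mice $M,M'$ are sound above $\delta$ and $M\|\delta=M'\|\delta$, then one is an initial segment of the other.

**(M3)** Let $Q$ be sound above $\gamma$ with degree $n$. Let $(Q_i,\pi_{ji})$ be an iteration of $Q$ by total measures with increasing critical points $\kappa_i\in[\gamma,\rho_n(Q_i))$. Put $H_i=Q_i\|\rho_n(Q_i)$. Then:

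- The $H_i$ form the corresponding iteration of $H_0$ by $\Sigma_0$-ultrapowers. Its maps are cofinal and $\Sigma_1$-elementary.
- $Q_i$ is $n$-sound and $\rho_{n+1}(Q_i)\le\gamma$. Its $n$th reduct is the $\Sigma_1$-hull of $\gamma\cup\{\kappa_j:j<i\}$ and the standard parameter.
- $Q$ is the collapse of the fine-structural hull of $\gamma$ and the standard parameters in $Q_i$. So any inner model containing $Q_i$ contains $Q$.

### The mouse $\mathfrak m$

Let $\delta$ be a cardinal of $M$. A set $D\subseteq\delta$ in $M$ is *thin below $\delta$* if it consists of regular non-measurable cardinals of $M$, and $D\cap\mu\notin U_\mu$ for every measurable $\mu<\delta$. Thus $U_\delta$ is isolated exactly when it contains a set thin below $\delta$.

"The top measure is isolated" is a $\Sigma_1$ statement, and "all proper initial segments are small" is $\Pi_1$. Both are therefore preserved in either direction by $\Sigma_1$-elementary maps.

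**Lemma 1.** *Suppose some mouse is not small. Then there is a unique active mouse $\mathfrak m$ whose top measure is not isolated, whose proper initial segments are small, and whose elements are all $\Sigma_1$-definable without parameters. The hypothesis holds if $0^{\rm sword}$ exists.*

*Proof.* Take a non-small mouse of least height, and let $\mathfrak m$ be the collapse of its $\Sigma_1$-hull of $\emptyset$. This is a mouse with the stated properties, sound above $\omega$ with degree $0$. Uniqueness follows from (M2).

The structure $0^{\rm sword}$ consists of an active mouse $M$, with top measure $F$ on $\kappa$, and a second measure $F'$ on $\kappa$ whose ultrapower has $F$ as its measure on $\kappa$. If $A\in F$, Łoś's theorem gives $A\cap\mu\in U_\mu$ for $F'$-almost all $\mu$. So $F$ is not isolated. ∎

### The Magidor iteration

Let $N$ be an inner model of ZFC, and let $\langle U_\lambda:\lambda\in\Delta\rangle\in N$ be a sequence of normal measures of $N$ with $\Delta\cap\lambda\notin U_\lambda$. A *system* is a sequence $A\in N\cap\prod_{\lambda\in\Delta}U_\lambda$. The Magidor iteration of Prikry forcings [M, G] adds a cofinal $\omega$-sequence to each $\lambda\in\Delta$.

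**(P1)** (Ben-Neria [BN]; see also [HW, §2].) In an outer model of $N$, let $s_\lambda\subseteq\lambda$ be cofinal of order type $\omega$, for $\lambda\in\Delta$. Then $\langle s_\lambda\rangle$ is generic over $N$ for the Magidor iteration if and only if:

- (a) for each system $A$, only finitely many pairs $(\lambda,\nu)$ satisfy $\nu\in s_\lambda\setminus A_\lambda$;
- (b) only finitely many tuples $\nu\le\nu'<\lambda<\lambda'$ satisfy $\nu\in s_\lambda$ and $\nu'\in s_{\lambda'}$.

**(P2)** If $N\models\mathrm{GCH}$, the Magidor iteration adds no reals and preserves cardinals and GCH.

For (P2), let $\mu$ be an infinite cardinal. The iteration over $\Delta\cap(\mu+1)$ is $\mu^+$-c.c. and has a dense subset of size at most $\mu^+$. The rest adds no subset of $\mu$, by the Prikry property and the closure of direct extensions.

## 3. The canonical iteration

Fix a mouse $Q$ that is sound above $\gamma$ with degree $n$. Put $\tau=\operatorname{cf}\rho_n(Q)$ and
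$$Z=\{\alpha>\gamma:\ \alpha\text{ is a limit ordinal, and }\alpha\in P\Leftrightarrow\tau\notin\Gamma\}.$$
The class $Z$ is definable in $(C,P)$ and contains no ordinal of cofinality $\tau$. It is stationary in every sufficiently large regular cardinal.

Call a cardinal $\delta$ of a premouse $M$ *visible* if there is $D\in M$, thin below $\delta$, with $D\cap Z$ unbounded in $\delta$. This depends only on $M|\delta^{+M}$.

Define the *canonical iteration* of $Q$, in the notation of (M3), by the following rule.

> At stage $i$, let $\kappa_i$ be the least measurable cardinal $\ge\gamma$ of $H_i$ that is not visible, and apply its measure $F_i$. Stop if there is none.

Using $F_i$ makes $\kappa_i$ non-measurable and changes neither measurability nor visibility below $\kappa_i$. So the critical points increase.

For $j<i$ and $A\subseteq\kappa_j$ in $H_j$,
$$A\in F_j\iff\kappa_j\in\pi_{ji}(A).\tag{1}$$
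Write $j\prec i$ if $j<i$ and $\pi_{ji}(\kappa_j)=\kappa_i$. If $B$ is a $\prec$-chain with no last element and $k=\sup B$, then
$$\pi_{jk}(\kappa_j)=\sup_{l\in B}\kappa_l\qquad(j\in B).\tag{2}$$
Indeed, an ordinal below $\pi_{jk}(\kappa_j)$ has a preimage below $\kappa_l$ at some stage $l\in B$, and so equals that preimage.

The next lemma adapts computations in [KMV1, W, Y].

**Lemma 2.** *Let $\rho>\gamma$ be regular and non-measurable in $H_i$, with $\rho\ne\kappa_j$ for all $j<i$. Then $\operatorname{cf}\rho=\tau$.*

*Proof.* First suppose $\rho>\sup_{j<i}\kappa_j$. By (M3), the reduct of $Q_i$ is the $\Sigma_1$-hull of some $\delta<\rho$ and one parameter. For $\beta<\operatorname{ht}H_i$, restrict its $\Sigma_1$ Skolem function to computations with witnesses in the $\beta$th level of the $S$-hierarchy. By amenability this restriction belongs to $H_i$.

By regularity, its values below $\rho$, on arguments from $\delta$ and the parameter, have a supremum $b_\beta<\rho$. The $b_\beta$ are nondecreasing and cofinal in $\rho$. So $\operatorname{cf}\rho=\operatorname{cf}\operatorname{ht}H_i=\tau$.

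In general, we may pass to the least stage whose critical point exceeds $\rho$, if there is one before $i$. So assume $\kappa_j<\rho$ for all $j<i$. The remaining case is that $i$ is a limit and $\rho=\sup_{j<i}\kappa_j$.

For large $j<i$ write $\rho=\pi_{ji}(\xi_j)$. Then $\xi_j$ is regular and non-measurable in $H_j$. Also $\xi_j\ge\kappa_j$, since otherwise $\rho=\xi_j<\kappa_j$. Hence $\xi_j>\kappa_j$, and the first case gives $\operatorname{cf}\xi_j=\tau$. An ultrapower map is continuous at each regular cardinal above its critical point. So $\pi_{ji}$ is continuous at $\xi_j$, and $\operatorname{cf}\rho=\tau$. ∎

**Lemma 3.** *Suppose $D$ witnesses that $\delta$ is visible in $H_i$, and $\kappa_j<\delta$ for all $j<i$. Then $\delta$ is measurable in $H_i$. Every sufficiently large element of $D\cap Z$ is some $\kappa_j$ with $\pi_{ji}(\kappa_j)=\delta$, and*
$$U_\delta=\{A\in H_i: A\subseteq\delta\text{ and }(D\cap Z)\setminus A\text{ is bounded in }\delta\}.\tag{3}$$
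*In particular $D\in U_\delta$, so $U_\delta$ is isolated.*

*Proof.* By Lemma 2, all elements of $D\cap Z$ are critical points. So $i$ is a limit. Take $\kappa_j\in D\cap Z$ with $j$ large enough that $D,\delta\in\operatorname{ran}\pi_{ji}$.

Put $\lambda=\pi_{ji}(\kappa_j)$, which is measurable in $H_i$. The preimage of $\delta$ is at least $\kappa_j$, so $\lambda\le\delta$. By (1), $D\cap\lambda\in U_\lambda$. Thinness forces $\lambda=\delta$.

If also $A\subseteq\delta$ lies in $\operatorname{ran}\pi_{ji}$, then (1) gives $A\in U_\delta\iff\kappa_j\in A$. This proves (3). ∎

**Lemma 4.** *If $F_i$ is isolated, then only finitely many $j\prec i$ have $\kappa_j\in Z$.*

*Proof.* Otherwise let $j_0<j_1<\cdots$ be the first $\omega$ such stages. They form a $\prec$-chain. Put $k=\sup_r j_r\le i$ and $\delta=\sup_r\kappa_{j_r}$. By (2), $\delta=\pi_{j_0k}(\kappa_{j_0})$.

By elementarity, $F_{j_0}$ contains a set $D$ thin below $\kappa_{j_0}$. By (1), every $\kappa_{j_r}$ lies in $\pi_{j_0k}(D)$. So $\delta$ is visible in $H_k$, and therefore $\kappa_k>\delta$. But then $\kappa_i=\pi_{ki}(\delta)=\delta<\kappa_k$, a contradiction. ∎

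**Lemma 5.** *If the canonical iteration never stops, it uses non-isolated measures at arbitrarily large stages. In particular, it stops if $Q$ is small.*

*Proof.* Let $\theta>|Q|$ be a large regular cardinal in which $Z$ is stationary. Then $|H_i|<\theta$ for $i<\theta$, and $i=\sup_{j<i}\kappa_j$ for club many $i<\theta$. At each such $i$, the point $\kappa_i$ has a preimage at an earlier stage.

By Fodor's lemma, that stage and that preimage are constant on a stationary set $B\subseteq Z$ of such $i$. So $B$ is a $\prec$-chain. If $i\in B$ is a limit point of $B$, then (2) gives $\kappa_i=i\in Z$. Thus all sufficiently large $i\in B$ have infinitely many $j\prec i$ with $\kappa_j\in Z$. Apply Lemma 4. ∎

## 4. Small mice belong to C

Let $R$ be the last $H_i$ if the canonical iteration stops. Otherwise let $R=\bigcup_iH_i|\kappa_i$.

**Lemma 6.** *Assume that $Q\notin C$, that $Q\|\gamma\in C$, and that*

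$(*)$ *whenever $\delta\ge\gamma$ is a cardinal of $R$ with $R\|\delta\in C$, every proper initial segment $M$ of $R$ with $\rho_\omega(M)=\delta$ belongs to $C$.*

*Then every set-sized initial segment of $R$ belongs to $C$, including $R$ itself if it is a set.*

*Proof.* We give one rule, definable in $(C,P)$, that produces $R\|\delta^{+R}$ from $R\|\delta$ whenever $\delta\ge\gamma$ is a cardinal of $R$ and $R\|\delta\in C$. This suffices. Start with $R\|\gamma=Q\|\gamma$, iterate the rule inside $(C,P)$, and take unions at limits. A level at a limit of cardinals is passive, so the unions are correct.

Fix $\delta$. Let $k$ be the least stage with $\kappa_k\ge\delta$, or the last stage if there is none. Then $Q_k|\delta^{+Q_k}=R|\delta^{+R}$. By (M3), $Q_k$ is sound above $\delta$ and $Q_k\notin C$.

*The passive part.* Let $\mathcal S$ be the collection of sound mice $M\in C$ that properly extend $R\|\delta$ and have $\rho_\omega(M)=\delta$. By (M1), it is definable in $C$ from $R\|\delta$.

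If $M\in\mathcal S$, then $Q_k$ is not an initial segment of $M$, because $Q_k\notin C$. By (M2), $M$ is a proper initial segment of $Q_k$. Since it projects to $\delta$, it is a proper initial segment of $R|\delta^{+R}$. Conversely, by $(*)$, every proper initial segment of $R$ above $\delta$ that projects to $\delta$ lies in $\mathcal S$.

Each ordinal in $(\delta,\delta^{+R})$ is collapsed by such a level. Hence $R|\delta^{+R}$ is the least passive premouse having $R\|\delta$ and all members of $\mathcal S$ as proper initial segments.

*The measure.* We claim that $\delta$ is measurable in $R$ if and only if it is visible in $R|\delta^{+R}$. If $\kappa_k=\delta$, both sides fail. Otherwise $R\|\delta^{+R}=H_k\|\delta^{+H_k}$. In that case measurability implies visibility by the iteration rule, and the converse is Lemma 3.

When $\delta$ is visible, formula (3), with any witness $D$, computes its measure in $(C,P)$. ∎

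**Proposition 7.** *If $Q$ is a small mouse, sound above $\gamma$, and $Q\|\gamma\in C$, then $Q\in C$.*

*Proof.* Choose a counterexample $(Q,\gamma)$ with $Q$ minimal in the mouse order, and then with the degree $n$ minimal. By Lemma 5 its canonical iteration has a last model $Q_\ell$. This is small, and $Q_\ell\notin C$ by (M3).

The proper initial segments of $R=H_\ell$ are small, sound, and strictly below $Q$ in the mouse order. So $(*)$ holds by minimality, and Lemma 6 gives $H_\ell\in C$.

Therefore $H_\ell\ne Q_\ell$, so $\delta=\rho_n(Q_\ell)$ is a cardinal of $Q_\ell$. Being $n$-sound, $Q_\ell$ is sound above $\delta$ with degree less than $n$. It is equivalent to $Q$ in the mouse order, and $Q_\ell\|\delta=H_\ell\in C$. Minimality of $n$ gives $Q_\ell\in C$, a contradiction. ∎

## 5. Genericity of the critical points

Assume that $\mathfrak m$ exists. Apply Section 3 with $Q=\mathfrak m$, $\gamma=\omega$ and $n=0$. Then $\tau=\omega$ and $H_i=Q_i$.

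Let $\Delta_i$ be the set of measurable cardinals of $H_i$ below its largest cardinal. Their measures are isolated, and the top measure of $H_i$ is not. By Lemma 3 the largest cardinal of $H_i$ is never visible, so the iteration never stops. Call $i$ a *top stage* if $F_i$ is the top measure. By Lemma 5 there are arbitrarily large top stages.

Put $N=R$. This is a proper class premouse, so it satisfies ZFC + GCH. It has the same reals as $\mathfrak m$, and its proper initial segments are small mice. At a top stage $i$, the models $N$ and $H_i$ have the same subsets of $\kappa_i$, and $\Delta_i$ is the set of measurables of $N$ below $\kappa_i$. Put
$$I=\{j:\kappa_j\in Z\},\qquad X=\{\kappa_j:j\in I\}.$$

**Lemma 8.**

1. *If $i$ is a top stage and $\lambda\in\Delta_i$, then $c_\lambda=\{\kappa_j:j\in I\cap i,\ \pi_{ji}(\kappa_j)=\lambda\}$ is cofinal in $\lambda$ and has order type $\omega$.*
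2. *$X$ is the class of $N$-regular cardinals in $Z$.*
3. *$C\subseteq\bigcup_\theta N[X\cap\theta]$.*

*Proof.* (1) Let $k$ be least with $\kappa_k\ge\lambda$. Since $\lambda$ remains measurable, $\kappa_k>\lambda$. So $\lambda$ is visible in $H_k$, and $c_\lambda$ is cofinal by Lemma 3. Each element of $c_\lambda$ has only finitely many predecessors in $c_\lambda$, by Lemma 4.

(2) Critical points are regular in $N$. Every other $N$-regular cardinal has cofinality $\omega$, by part (1) if it is measurable and by Lemma 2 if not. So it is not in $Z$.

(3) For a limit ordinal $\alpha$, the ordinals $\alpha$ and $\operatorname{cf}^N\alpha$ have the same true cofinality. So $\alpha\in Z$ if and only if $\operatorname{cf}^N\alpha\in X$. Hence $P\cap\theta$ and $L_\theta[P]$ belong to $N[X\cap\theta]$. ∎

The sets $c_\lambda$ omit the points of $X$ that come from top stages. We must place these in Prikry sequences too. For $j<i$, define the set of *possible targets* of $\kappa_j$ by
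$$T(j,i)=\begin{cases}\{\pi_{ji}(\kappa_j)\}&\text{if $j$ is not a top stage,}\\ \{\pi_{j+1,i}(\mu):\mu\in\Delta_{j+1},\ \mu>\kappa_j\}&\text{if $j$ is a top stage.}\end{cases}$$
Then $T(j,i)\subseteq\Delta_i\setminus(\kappa_j+1)$, and $T(j,i)=\pi_{ki}[T(j,k)]$ for $j<k\le i$. Consequently,
$$j<k\le i\text{ and $k$ is a top stage}\ \Longrightarrow\ T(j,i)\subseteq\kappa_k.\tag{4}$$

A *system of $H_i$* is an element of $H_i\cap\prod_{\lambda\in\Delta_i}U_\lambda$. Call $j<i$ *good* for such a system $A$ if $\kappa_j\in A_\lambda$ for some $\lambda\in T(j,i)$. For non-top stages, the next lemma is essentially in [HW, §2].

**Lemma 9.** *For every stage $i$ and every system $A$ of $H_i$, all but finitely many $j\in I\cap i$ are good for $A$.*

*Proof.* We first show:
$$\text{if $j<i$ and $B$ is a system of $H_j$, then $j$ is good for $\pi_{ji}(B)$.}\tag{5}$$
If $j$ is not a top stage, apply (1) to $B_{\kappa_j}$.

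If $j$ is a top stage, the set $\kappa_j\setminus\bigcup_\mu B_\mu$ has measure zero for every $U_\mu$ with $\mu\in\Delta_j$. Since $F_j$ is not isolated, this set is not in $F_j$. So $\bigcup_\mu B_\mu\in F_j$, and $\kappa_j\in\pi_{j,j+1}(B)_\mu$ for some $\mu\in\Delta_{j+1}$. Necessarily $\mu>\kappa_j$. Applying $\pi_{j+1,i}$, which fixes $\kappa_j$, proves (5).

Now we use induction on the stage.

*Limit stage $i$.* Write $A=\pi_{ki}(B)$ with $k<i$. Every $j\in[k,i)$ is good for $A$ by (5). Every $j<k$ that is good for $B$ is good for $A$. Apply the induction hypothesis to $B$.

*Successor stage $i+1$.* Put $\kappa=\kappa_i$ and $\pi=\pi_{i,i+1}$. Write $A=\pi(f)(\kappa)$, where $f\in H_i$ and every $f(\xi)$ is a system. For $\lambda\in\Delta_i$ put
$$B_\lambda=\begin{cases}A_\lambda&\lambda<\kappa,\\ \kappa&\lambda=\kappa,\\ \bigcap_{\xi<\kappa}f(\xi)_\lambda&\lambda>\kappa.\end{cases}$$
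This is a system of $H_i$, because $H_i$ and $H_{i+1}$ have the same subsets of $\kappa$ and each $U_\lambda$ is $\lambda$-complete in $H_i$.

If $\lambda\ne\kappa$ and $\nu\in B_\lambda\cap\kappa$, then $\nu\in A_{\pi(\lambda)}$. So if $j<i$ is good for $B$ and $\kappa\notin T(j,i)$, then $j$ is good for $A$.

It remains to see that $\kappa\in T(j,i)$ for only finitely many $j\in I\cap i$. If this ever happens, then $\kappa\in\Delta_i$, so $F_i$ is isolated. Lemma 4 then allows only finitely many non-top $j$. By (4), a top stage $j$ with $\kappa\in T(j,i)$ must be the last top stage before $i$. ∎

**Proposition 10.** *Let $i$ be a top stage, and let $V[h]$ be a generic extension in which $H_i$ is countable. In $V[h]$ there is a sequence $\langle s_\lambda:\lambda\in\Delta_i\rangle$, generic over $N$ for the Magidor iteration, with $\bigcup_\lambda s_\lambda=X\cap\kappa_i$.*

*Proof.* Work in $V[h]$, keeping $Z$, $I$, $X$ and the iteration as defined in $V$. The systems of $N$ on $\Delta_i$ are the systems of $H_i$, so there are countably many. Choose systems $A^0,A^1,\dots$, decreasing coordinatewise, such that $A^0_\lambda=\lambda$ and every system contains some $A^r$ coordinatewise.

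Enumerate $I\cap i$ without repetition as $\langle j_k:k<\omega\rangle$. Every $j_k$ is good for $A^0$, by (5). Let $r(k)$ be the largest $r\le k$ such that $j_k$ is good for $A^r$, and choose a witness $t(j_k)\in T(j_k,i)$. By Lemma 9, $r(k)\to\infty$. Put
$$s_\lambda=\{\kappa_j:j\in I\cap i,\ t(j)=\lambda\}.$$

The union of these sets is $X\cap\kappa_i$. By (4), distinct top stages have disjoint sets of possible targets. So $s_\lambda$ consists of $c_\lambda$ and at most one further point below $\lambda$. By Lemma 8 it is cofinal in $\lambda$ of order type $\omega$.

Condition (a) of (P1) holds because $r(k)\to\infty$.

For (b), suppose that $\kappa_j\in s_\lambda$, $\kappa_l\in s_{\lambda'}$ and $\kappa_j\le\kappa_l<\lambda<\lambda'$. Since $t(j)\ne t(l)$, we have $j<l$. Write $\lambda=\pi_{li}(\bar\lambda)$ with $\bar\lambda\in T(j,l)\subseteq\Delta_l$. Then $\bar\lambda\ge\kappa_l$, since otherwise $\lambda=\bar\lambda<\kappa_l$. Therefore $l$ is not a top stage, and
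$$\lambda'=\pi_{li}(\kappa_l)\le\pi_{li}(\bar\lambda)=\lambda,$$
a contradiction. So there are no such tuples, and (P1) applies. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** By Lemma 8(3) and Proposition 10, each set in $C$ belongs to a generic extension of $N$ by a Magidor iteration. By (P2), every real of $C$ belongs to $N$, and hence to $\mathfrak m$.

Since $\mathfrak m$ is pointwise $\Sigma_1$-definable, its $\Sigma_1$-theory is a real outside $\mathfrak m$. Thus $\mathfrak m\notin C$.

Lemma 6 now applies to $Q=\mathfrak m$, with $(*)$ supplied by Proposition 7. So every proper initial segment of $N$ belongs to $C$. By Lemma 8(2), each $X\cap\theta$ belongs to $C$. This proves part 1, and shows that $C$ and $\mathfrak m$ have the same reals.

Suppose $C$ contained a function collapsing a cardinal of $N$, or an injection of $\mu^{++N}$ into $\mathcal P(\mu)$ for an infinite cardinal $\mu$ of $N$. That function would lie in one of the Magidor extensions, contradicting (P2). So $C$ has the same cardinals as $N$ and satisfies GCH. This proves part 2.

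For part 3 only, we use the following facts about the core model $K$ when $0^{\rm sword}$ does not exist [Z].

- $K$ satisfies $V=K$ and is invariant under set forcing.
- Every measurable cardinal is measurable in $K$.
- A proper class mouse that computes successor cardinals correctly is universal, and hence is a simple iterate of $K$.

These apply in inner models contained in $C$, since $\mathfrak m\notin C$. Applied inside $N$, they show that $N$ is a simple iterate of $K^N$. By elementarity $N\models V=K$, so the iteration map is the identity by Kunen's theorem. Thus $N=K^N$, with the same measure sequence.

Suppose $\kappa$ is measurable in $C$. By part 1 it is measurable in some $N[X\cap\theta]$. This model is intermediate between $N$ and a set-generic extension, so it is itself a set-generic extension of $N$. Its core model is therefore $N$, and $\kappa$ is measurable in $N$.

Then $\kappa$ is visible, with a witness $D\in N$. By Lemmas 3 and 8(1), a tail of $D\cap Z$ is cofinal in $\kappa$ of order type $\omega$. This set belongs to $C$, a contradiction. ∎

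**Proof of Theorem B.** If $C$ contained a non-small mouse, the construction in Lemma 1 would give $\mathfrak m\in C$. We have just shown that this is impossible. The converse is Proposition 7 with $\gamma=\omega$. ∎

## 7. A measurable cardinal in C\*

We code a set of fixed points of an iteration map into cofinalities. We then recover the original model by collapsing a hull, in the spirit of [EF, §3].

The coding uses a variant of Namba forcing, as in [KMV1, §6]. For completeness we include the game argument, which is of the kind used by Rubin and Shelah.

**Lemma 11.** *Let $\Lambda$ be a nonempty countable set of uncountable regular cardinals. There is a set forcing that gives cofinality $\omega$ to every member of $\Lambda$ and to no other uncountable regular cardinal.*

*Proof.* A node $s$ of a tree $T\subseteq(\sup\Lambda)^{<\omega}$ is *$\lambda$-splitting* if $\{\eta<\lambda:s^\frown\eta\in T\}$ is unbounded in $\lambda$. Conditions are the nonempty trees in which every node has a $\lambda$-splitting extension for each $\lambda\in\Lambda$. They are ordered by inclusion. By density, the entries of the generic branch are unbounded in each $\lambda\in\Lambda$.

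Let $\rho\notin\Lambda$ be regular and uncountable, and let $T\Vdash\dot f:\omega\to\rho$. List $\Lambda$ as $\langle\lambda_n:n<\omega\rangle$, with every member repeated infinitely often.

For $a\in\prod_{k<n}\lambda_k$ we choose a condition $T_a$ and a $\lambda_n$-splitting node $s_a\in T_a$ extending its stem. Start with $T_\emptyset=T$. Given $s_a$, list its immediate successors below $\lambda_n$ increasingly as $\eta_\xi$, for $\xi<\lambda_n$. Choose $T_{a^\frown\xi}\subseteq T_a$, with stem extending $s_a{}^\frown\eta_\xi$, that forces a value $v(a^\frown\xi)$ for $\dot f(n)$.

For $\beta<\rho$ consider the following game. In round $n$, player I plays $\zeta_n<\lambda_n$, and player II answers with $\xi_n\in(\zeta_n,\lambda_n)$. Player II wins if $v(\xi_0,\dots,\xi_n)<\beta$ for all $n$. The game is closed, hence determined.

Suppose I has a winning strategy $\sigma_\beta$ for every $\beta<\rho$. Take an elementary submodel $Y$ of a large $H_\chi$ that contains $v$, $\langle\lambda_n\rangle$ and $\langle\sigma_\beta\rangle$, with $\beta^*=Y\cap\rho\in\rho$. Player II can answer $\sigma_{\beta^*}$ with moves in $Y$:

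- If $\lambda_n<\rho$, then $\lambda_n\subseteq Y$, so any answer works.
- If $\lambda_n>\rho$, she plays $\big(\sup_{\beta<\rho}\sigma_\beta(\xi_0,\dots,\xi_{n-1})\big)+1$.

All resulting values of $v$ lie in $Y\cap\rho=\beta^*$. So II defeats $\sigma_{\beta^*}$, a contradiction.

Thus II has a winning strategy for some $\beta$. Let $B$ be the tree of her finite sequences of moves under it. Each $a\in B$ of length $n$ has $\lambda_n$ immediate successors in $B$. So the initial segments of the nodes $s_a$, for $a\in B$, form a condition $T'\subseteq T$.

For each $n$, every branch of $T'$ passes through some $s_a$ with $a\in B$ of length $n+1$. The part of $T'$ comparable with this $s_a$ is contained in $T_a$. Hence $T'$ forces $\operatorname{ran}\dot f\subseteq\beta$. ∎

**Proof of Theorem C.** Work in $V=L[U]$, where $U$ is a normal measure on $\kappa$. We use the basic theory of this model [K, §§19–20]. In particular, GCH holds and $\mathcal P(\kappa)\subseteq L_{\kappa^+}[U]$.

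Put $\theta=\kappa^{+++}$. Iterate $U$ for $\theta$ steps, with models $M_\alpha$, maps $j_{0\alpha}$ and critical points $\kappa_\alpha$. Let $j:V\to M=L[U']$ be the final map. The critical points form a club in $\theta=j(\kappa)$, and their tails generate $U'$. Every element of $M$ has the form $j(f)(a)$ with $a\in[\theta]^{<\omega}$.

If $\nu$ is a strong limit cardinal of cofinality greater than $\theta$, then $j(\nu)=\nu$, and hence $j(\nu^+)=\nu^+$. So we may choose a set $\Lambda$ of $\kappa^+$ regular cardinals above $j(\kappa^+)$, all fixed by $j$.

Force with $\operatorname{Col}(\omega,\kappa^+)$, and then with the forcing of Lemma 11 for $\Lambda$. Call the extension $W$. Its class of ordinals of cofinality $\omega$ is
$$P=\{\alpha\text{ limit}:\operatorname{cf}^V\alpha\le\kappa^+\text{ or }\operatorname{cf}^V\alpha\in\Lambda\}.$$
This class is definable in $V$, so $C=(C^*)^W=L[P]\subseteq V$. It remains to show that $U\in C$.

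*Step 1: $U'\in C$.* This follows the argument of [KMV1]. The Dodd–Jensen core model is invariant under set forcing and has the same subsets of $\theta$ as $M$ [DJ]. It is contained in $C$ by [KMV1, Theorem 5.5]. Therefore $C$ contains
$$E=\{\rho\in(\kappa,\theta):\rho\text{ is regular in }M\text{ and }\rho\notin P\}.$$
This set contains $\kappa_\alpha$ whenever $\operatorname{cf}^V\alpha=\kappa^{++}$, so it is unbounded in $\theta$.

It contains only critical points. Indeed, suppose that $\kappa_\alpha<\rho<\kappa_{\alpha+1}$ and $\rho$ is regular in $M$, hence in $M_{\alpha+1}$. Every ordinal below $\rho$ is $j_{0,\alpha+1}(f)(a)$ for some $f:[\kappa]^{<\omega}\to\kappa$ and $a\in[\kappa_\alpha+1]^{<\omega}$. For fixed $f$, these values below $\rho$ are bounded in $\rho$. There are $\kappa^+$ functions $f$, so $\operatorname{cf}^V\rho\le\kappa^+$ and $\rho\in P$.

Thus the tail filter of $E$ agrees with $U'$ on $M$. Constructing relative to this filter inside $C$ gives $M$ and $U'$.

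*Step 2: $\Lambda\in C$.* Let $\rho>j(\kappa^+)$ be regular in $M$, and put $\lambda=\operatorname{cf}^V\rho$. Take a cofinal sequence $\langle j(f_\xi)(a_\xi):\xi<\lambda\rangle$ in $\rho$. Its range is contained in the set
$$\{j(\vec f)_\zeta(a):\zeta<j(\lambda),\ a\in[\theta]^{<\omega}\}\in M.$$
Since $\rho>\theta$ is regular in $M$, we get $\lambda\le\rho\le j(\lambda)$. So $\lambda>\kappa^+$, and if $\lambda\in\Lambda$ then $\rho=\lambda$. Therefore
$$\Lambda=\{\rho>j(\kappa^+):\rho\text{ is regular in }M\text{ and }\rho\in P\}\in C.$$

*Step 3: $U\in C$.* Choose a regular $\chi>\sup\Lambda$ fixed by $j$. Let $Y$ be the definable hull of $\kappa\cup\Lambda\cup\{U\}$ in $L_\chi[U]$. Let $Y'$ be the definable hull of $\kappa\cup\Lambda\cup\{U'\}$ in $L_\chi[U']$. By Steps 1 and 2, $Y'\in C$. Since $j$ fixes $\kappa\cup\Lambda$ pointwise, it maps $Y$ isomorphically onto $Y'$.

The collapse of $Y$ fixes the subsets of $\kappa$ in $Y$, so its range is some $L_\beta[U]$. Since $\Lambda\subseteq Y$, we have $\beta\ge\kappa^+$. This range thus contains $\mathcal P(\kappa)$, and the collapse sends $U$ to $U$. Hence the collapse of $Y'$ sends $U'$ to $U$, and $U\in C$.

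We conclude that $(C^*)^W=L[U]$. ∎
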